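# Chvátal's toughness conjecture holds for every χ-bounded class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chvátal conjectured in 1973 that every sufficiently tough graph is Hamiltonian. We prove this for every hereditary χ-bounded class of graphs, with a constant depending on the class. This settles the open case of $P_5$-free graphs, and also covers $P_t$-free graphs for every $t$ and all perfect graphs. We further prove that, for every $r$, all sufficiently highly connected $K_{1,r+1}$-free graphs are Hamiltonian, which was open even for $K_{1,4}$-free graphs. For line graphs of hypergraphs of rank $r$, connectivity $1393r$ suffices, which proves a conjecture of Gu, Lai and Song. In each case we obtain Hamilton-connectedness.

## 1. Introduction

Graphs are finite and simple unless called multigraphs. A graph $G$ is *$\tau$-tough* if $|S|\ge \tau\, c(G-S)$ whenever the number $c(G-S)$ of components of $G-S$ is at least two. It is *Hamilton-connected* if every two distinct vertices are the ends of a Hamilton path. A Hamilton-connected graph with at least three vertices is Hamiltonian.

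A graph is *$F$-free* if it has no induced copy of $F$. A hereditary class is *χ-bounded* if there is a nondecreasing function $f$ such that $\chi(G)\le f(\omega(G))$ for all its members. We write $N(X)$ for the set of vertices **outside** $X$ that have a neighbour in $X$.

### Previous results

Chvátal [5] conjectured that, for some constant $\tau_0$, every $\tau_0$-tough graph with at least three vertices is Hamiltonian. Bauer, Broersma and Veldman [2] showed that $\tau_0\ge 9/4$ would be necessary. The conjecture is open. Three lines of partial results are relevant here.

**Subclasses of perfect graphs.** The conjecture holds for cocomparability graphs (Deogun, Kratsch and Steiner [6]) and for chordal graphs (Chen, Jacobson, Kézdy and Lehel [4]). The constant for chordal graphs was lowered from 18 to 10 by Kabela and Kaiser [12], and recently to 2 in [23].

**Excluded linear forests.** The conjecture holds for $2K_2$-free graphs (Broersma, Patel and Pyatkin [3]) and for $(P_4\cup P_1)$-free graphs (Shan [18]). After the work of Shan and Tanyel [19], it is known for $F$-free graphs for every five-vertex linear forest $F$ except $P_5$. It also holds for $F=P_2\cup kP_1$ (Shi and Shan [20]) and for $F=P_3\cup kP_1$ [22].

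**Excluded stars.** For $K_{1,r+1}$-free graphs, large toughness is equivalent to large connectivity. Kaiser and Vrána [13] proved that 6-connected claw-free graphs are Hamiltonian. For $r\ge3$, Jackson and Wormald [10] asked whether $(r+1)$-connected $K_{1,r+1}$-free graphs are Hamiltonian. It was not known whether *any* connectivity suffices, even for $r=3$; see [14]. Ryjáček, Vrána and Wang [16] handled $\{K_{1,4},K_{1,4}+e\}$-free graphs. Gu, Lai and Song [7] conjectured that some connectivity $\phi(r)$ suffices for line graphs of hypergraphs of rank $r$, which are $K_{1,r+1}$-free. Kaiser and Vrána [14] proved this for $r=3$, with $\phi(3)=52$.

### New results

All our results come from the following theorem, which has no forbidden-subgraph hypothesis.

**Theorem 1.** *Let $G$ be a 200-tough graph. Let $\mathcal Q$ be a family of pairwise disjoint cliques of $G$, each with at least 200 vertices, and let $R$ be the set of vertices in none of them. If $|N(X)|\ge 6|X|$ for every $X\subseteq R$, then $G$ is Hamilton-connected.*

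Define
$$\rho(G)=\max\left\{\frac{|X|}{\alpha(G[X])}:\ \emptyset\ne X\subseteq V(G),\ \ \omega(G[X])\le199\right\}.$$

**Theorem 2.** *Every $\max\{200,7\rho(G)\}$-tough graph $G$ is Hamilton-connected. In particular, in a hereditary class that is χ-bounded by $f$, every $\max\{200,7f(199)\}$-tough graph is Hamilton-connected.*

Gyárfás [8] proved that $P_t$-free graphs satisfy $\chi\le (t-1)^{\omega-1}$. Perfect graphs satisfy $\chi=\omega$. The classes in (c) below are also known to be χ-bounded; see the survey [17]. Theorem 2 therefore gives the following.

**Corollary 3.**

- **(a)** *For $t\ge3$, every $7(t-1)^{198}$-tough $P_t$-free graph is Hamilton-connected. Hence Chvátal's conjecture holds for $F$-free graphs for every linear forest $F$.*
- **(b)** *Every 1393-tough perfect graph is Hamilton-connected.*
- **(c)** *Chvátal's conjecture holds for circle graphs, for graphs with no odd hole, and, for each fixed $\ell$, for graphs with no induced cycle longer than $\ell$.*

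**Theorem 4.** *Let $r\ge2$.*

- **(a)** *Every $200r$-connected $K_{1,r+1}$-free graph with minimum degree at least $7\binom{r+199}{r}$ is Hamilton-connected. In particular, sufficiently large connectivity alone suffices.*
- **(b)** *Every $1393r$-connected line graph of a hypergraph of rank at most $r$ is Hamilton-connected.*

The linear dependence on $r$ in (b) is necessary. The graph $K_{r-1,r}$ is $(r-1)$-connected and not Hamiltonian, and it is the line graph of the hypergraph of rows and columns of an $(r-1)\times r$ array.

We do not prove Chvátal's conjecture for all graphs. Nor do we obtain the sharp connectivities $r+1$ and $2r$ proposed in [10] and [7]. Our constants are not optimised, and for the special classes treated earlier, the earlier constants are better.

### Method

Our use of cliques resembles the splicing idea that de Lima, Nikabadi and Rzążewski [15] use to bound longest path transversals. A clique, or a connected dominating set, acts as a junction. A few reserved vertices give access to it from the rest of the graph, and a path that reaches it can be rerouted through its unused vertices. They use this to lengthen a single path. We use unboundedly many junctions at once to build a spanning path.

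We first give each vertex of $R$ five private neighbours, forming a forest whose leaves lie in the cliques. We then reserve two systems of short *links*. The first connects the cliques, and the second corrects parities. This follows Jaeger's observation [11] that two edge-disjoint spanning trees yield a spanning Eulerian subgraph, a version of which is also used in [14].

The difficulty is that the cliques joined by a link depend on how its ends are routed through the forest. These routes can be arbitrarily long and must avoid all the other links. We postpone the choice of routes by means of a majority colouring, so that a link may become usable only after other links have been chosen. Lemma 5 makes disjoint choices in this adaptive setting. It is in the spirit of Haxell's matching theorem [9] and the matroid version of Aharoni and Berger [1]. Hypergraph matchings were earlier applied to toughness in [12].

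The proof of Theorem 1 uses no outside results other than Hall's theorem and Euler's theorem.

## 2. An adaptive selection lemma

Consider a finite partially ordered set of *states* with a least element. Each state $p$ has a rank $\operatorname{rk}(p)\in\{0,\dots,\ell\}$. The least state has rank 0, and $p<q$ implies $\operatorname{rk}(p)<\operatorname{rk}(q)$.

There is also a set of *moves*. Each move $g$ has a set $\operatorname{res}(g)$ of at most two *resources*, and is *available* at certain states. If $g$ is available at $p$, then applying it gives a state $p+g$. We assume the following.

- **(A1)** If $g$ is available at $p$, then $p\le p+g$ and $\operatorname{rk}(p+g)\le \operatorname{rk}(p)+1$.
- **(A2)** If $g$ is available at $p$ and $p\le q$, then $g$ is available at $q$ and $p+g\le q+g$.

An application of $g$ is *idle* if $p+g=p$. A sequence of moves is *legal* if the moves can be applied in turn, starting from the least state, and their resource sets are pairwise disjoint. A *run* is a legal sequence with no idle application.

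The length of a run equals the rank of its final state. Deleting the idle applications from a legal sequence gives a run with the same final state. A move or sequence *avoids* a set $Z$ if it uses no resource in $Z$.

**Lemma 5.** *Suppose that for every state $p$ of rank $k<\ell$ and every set $Z$ of at most $4(\ell-k-1)$ resources, some move avoiding $Z$ is available and not idle at $p$. Then there is a run of length $\ell$.*

*Proof.* We prove the following statement by induction on $k$.

> Let $p$ have rank $k<\ell$, and let $|Z|\le4(\ell-k-1)$. If some run avoiding $Z$ ends at $p$, then some run avoiding $Z$ ends at a state strictly above $p$.

The lemma follows by applying this repeatedly with $Z=\emptyset$, starting from the empty run.

Choose a move $g$ that avoids $Z$ and is available and not idle at $p$. Consider all runs that avoid $Z$ and end at $p$, written as concatenations $AB$ in which the initial segment $A$ avoids $\operatorname{res}(g)$. The segment $A$ may be empty. Choose the run and the decomposition so that the length $j$ of $A$ is as large as possible.

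If $j=k$, then $A$ followed by $g$ is the required run. This covers the case $k=0$.

Suppose that $j<k$. Let $Z'$ consist of $Z$, the resources of $g$, and the resources used by $B$. Then $A$ avoids $Z'$, and
$$|Z'|\le 4(\ell-k-1)+2+2(k-j)\le4(\ell-j-1).$$
By induction, some run $A'$ avoiding $Z'$ ends strictly above the final state of $A$. In particular, $A'$ has length greater than $j$.

The sequences $A'$ and $B$ use disjoint sets of resources. By (A2), the sequence $A'B$ is legal and ends at a state $q\ge p$. It also avoids $Z$. Delete its idle applications, none of which lies in $A'$. The result is a run that avoids $Z$, ends at $q$, and begins with $A'$. Since $A'$ avoids $\operatorname{res}(g)$, the maximality of $j$ rules out $q=p$. Hence $q>p$. ∎

## 3. Proof of Theorem 1

Complete graphs are Hamilton-connected, so assume that $G$ is not complete. A noncomplete $\tau$-tough graph has minimum degree at least $2\tau$, as one sees by deleting the neighbourhood of a vertex of minimum degree. Thus $\delta(G)\ge400$.

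Fix distinct vertices $x,y$. We shall find a Hamilton path from $x$ to $y$. Remove $x$ and $y$ from any cliques of $\mathcal Q$ that contain them, and put them in $R$. Keeping the same notation, we now have
$$x,y\in R,\qquad |Q|\ge198\ \ (Q\in\mathcal Q),\qquad |N(X)|\ge5|X|\ \ (X\subseteq R).\tag{1}$$
For $|X|\le13$, the last inequality follows from $\delta(G)\ge400$. For $|X|\ge14$, the original hypothesis applied to $X\setminus\{x,y\}$ gives $|N(X)|\ge6(|X|-2)-2\ge5|X|$.

Put $H=V(G)\setminus R$ and $h=|\mathcal Q|$. Since $N(R)\neq\emptyset$, we have $h\ge1$.

### 3.1. A forest with leaves in the cliques

The next lemma iterates the "expansion lemma" argument from kernelization; compare Thomassé [21].

**Lemma 6.** *There are pairwise disjoint five-element sets $C(v)\subseteq N(v)$, for $v\in R$, and a linear order of $R$ in which each $v$ comes after all vertices of $C(v)\cap R$.*

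*Proof.* We prove the statement with $R$ replaced by any $X\subseteq R$, by induction on $|X|$. The empty case is trivial, so let $X\neq\emptyset$. For $Y\subseteq X$, put
$$D(Y)=\{z\in N(X): N(z)\cap X\subseteq Y\}.$$
Then $D(\emptyset)=\emptyset$, and $|D(X)|\ge5|X|$ by (1). Choose a minimal nonempty $Y\subseteq X$ with $|D(Y)|\ge5|Y|$.

For every nonempty $A\subseteq Y$ we have $|D(Y\setminus A)|\le5|Y\setminus A|$. Hence $D(Y)\setminus D(Y\setminus A)$ has at least $5|A|$ vertices, and each of them has a neighbour in $A$. By Hall's theorem, there are disjoint five-element sets $C(v)\subseteq N(v)\cap D(Y)$ for $v\in Y$. These sets lie outside $X$.

Apply the induction hypothesis to $X\setminus Y$. The resulting sets avoid $D(Y)$, since no vertex of $D(Y)$ has a neighbour in $X\setminus Y$. Order $X$ by listing $Y$ first and then $X\setminus Y$ in its inductive order. ∎

Fix such sets. Call the vertices of $C(v)$ the *children* of $v$, and call $v$ their *parent*. Every vertex has at most one parent, and vertices of $H$ have no children. Repeatedly passing from a vertex to one of its children always ends in $H$.

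Partition $V(G)$ into *cells*. These are the sets $C(v)$ for $v\in R$, together with a singleton for each vertex that has no parent.

A *link* is one of the following:

- an edge $uv$ of $G$;
- a path $uwv$, where $w\in R$ and $u,v$ are distinct children of $w$.

In both cases $u$ and $v$ are the *ends* of the link. In the second case $w$ is its *centre*. A link meets at most two cells, and it has at most two vertices in any one cell.

### 3.2. Majority colourings

Let $\pi$ be a partition of $\mathcal Q$ into blocks. We define a partial colouring of $V(G)$ whose colours are the blocks of $\pi$.

- A vertex of a clique $Q\in\mathcal Q$ receives the block containing $Q$.
- The vertices of $R$ are treated with children before parents. A vertex receives colour $B$ if at least four of its five children have colour $B$. If there is no such $B$, it stays uncoloured.

Write $\pi\le\pi'$ if every block of $\pi$ is contained in a block of $\pi'$. Induction from children to parents gives the following monotonicity property.

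**(M)** If $\pi\le\pi'$ and $v$ has colour $B$ under $\pi$, then $v$ is coloured under $\pi'$ by the block containing $B$.

Under the partition with a single block, every vertex is coloured.

**Lemma 7.** *Let $\pi$ have $m\ge2$ blocks, and let $Z$ be a set of at most $8(m-1)$ cells. Then there is a link that meets no cell of $Z$ and whose ends are both coloured, with different colours.*

*Proof.* Suppose not. Let $W$ be the union of the cells in $Z$, so that $|W|\le5|Z|$. Let $D\subseteq R$ be the set of uncoloured vertices. Let $D_0\subseteq D$ consist of those with at most one uncoloured child.

Every vertex of $D\setminus D_0$ has at least two children in $D$, and no vertex has two parents. Thus $2|D\setminus D_0|\le|D|$, that is,
$$|D\setminus D_0|\le|D_0|.$$

A vertex $w\in D_0$ has at least four coloured children. They do not all have the same colour, because $w$ is uncoloured. So $w$ is the centre of a link whose ends have different colours. By assumption this link meets a cell of $Z$, which means that $w\in W$ or $C(w)\in Z$. Therefore $|W\cup D_0|\le6|Z|$. The set $S=W\cup D$ then satisfies
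$$|S|\le|W\cup D_0|+|D\setminus D_0|\le12|Z|\le96(m-1).\tag{2}$$

Every vertex of $G-S$ is coloured. No edge of $G-S$ joins different colours, since such an edge would be a link of the required kind. So each component of $G-S$ has a single colour.

If a colour does not occur in $G-S$, then all cliques in that block lie in $S$. By (1) and (2), there are at most $|S|/198<(m-1)/2$ such colours. Hence $c(G-S)>(m+1)/2>1$. Toughness now gives $|S|>100(m+1)$, contradicting (2). ∎

### 3.3. Two systems of links

We apply Lemma 5 with the following data.

- A state is a pair $(\pi_1,\pi_2)$ of partitions of $\mathcal Q$, and states are ordered coordinatewise. The rank of a state is $2h-|\pi_1|-|\pi_2|$, so $\ell=2h-2$.
- A move is a pair $(g,i)$, where $i\in\{1,2\}$ and $g$ is a link that meets neither the cell containing $x$ nor the cell containing $y$. Its resources are the cells that $g$ meets.
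- The move $(g,i)$ is available if both ends of $g$ are coloured under $\pi_i$. It merges the two blocks of $\pi_i$ that colour these ends, and does nothing if they are equal.

Condition (A1) is clear, and (A2) follows from (M).

To check the hypothesis of Lemma 5, take a state of rank $k<\ell$ and a set $Z$ of at most $4(\ell-k-1)$ cells. Choose $i$ so that $m=|\pi_i|$ is as large as possible. Then $m\ge2$ and $\ell-k\le2(m-1)$. After adding the cells containing $x$ and $y$ to $Z$, we have at most $4(\ell-k)\le8(m-1)$ cells. Lemma 7, applied to $\pi_i$, supplies the required move.

We obtain a run of length $2h-2$. For $i=1,2$, let $M_i$ be the set of links that it uses in coordinate $i$. That coordinate passes through a chain
$$\pi_i^0<\pi_i^1<\dots<\pi_i^{h-1}$$
from the partition into singletons to the partition with one block. The ends of the $j$th link of $M_i$ have different colours under $\pi_i^{j-1}$, and merging these two colours gives $\pi_i^j$.

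No cell is met by two moves of the run. Hence $M_1\cap M_2=\emptyset$, and the chosen links are pairwise vertex-disjoint. They also avoid $x$ and $y$. Let $U$ consist of $x$, $y$ and all vertices of the chosen links. Then
$$|C(v)\cap U|\le2\qquad\text{for every }v\in R.\tag{3}$$

### 3.4. Routes to the cliques

Let $v\in R$ and $i\in\{1,2\}$. Consider the first partition in the $i$th chain under which $v$ is coloured. Let $A_i(v)$ be the set of children of $v$ that have the same colour as $v$ under this partition. Then $|A_i(v)|\ge4$, so $|A_i(v)\setminus U|\ge2$ by (3). We can therefore choose **distinct** children
$$c_1(v)\in A_1(v)\setminus U,\qquad c_2(v)\in A_2(v)\setminus U.$$
By (M), whenever $v$ is coloured under some $\pi_i^j$, the child $c_i(v)$ has the same colour.

For any vertex $v$, let $F_i(v)$ be the path
$$v,\ c_i(v),\ c_i(c_i(v)),\ \dots$$
continued until it reaches $H$. If $v\in H$, this is the one-vertex path $v$. All vertices of $F_i(v)$ after the first lie outside $U$. Let $q_i(v)\in\mathcal Q$ be the clique containing the last vertex of $F_i(v)$. Following the path, we see that
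$$\text{if $v$ has colour $B$ under $\pi_i^j$, then }q_i(v)\in B.\tag{4}$$

Define a multigraph $T_i$ on the vertex set $\mathcal Q$ by taking one edge $q_i(u)q_i(v)$ for each link of $M_i$ with ends $u,v$. By (4), the $j$th of these edges joins the two blocks merged at step $j$. Consequently,
$$T_1\text{ and }T_2\text{ are spanning trees on }\mathcal Q.\tag{5}$$

### 3.5. Covering $R$ by paths

From now on, a *centre* means the centre of a link in $M_1\cup M_2$. For each three-vertex link in $M_2$, fix which of its ends is called $u$ and which is called $v$. Let $G^+$ be $G$ with the edge $xy$ added if it is absent.

For each $J\subseteq M_2$, define a spanning subgraph $L_J$ of $G^+$ in three steps.

**Step 1.** Include $xy$ and all edges of the links in $M_1$. For a link $uv\in M_2$, include its edge if and only if the link belongs to $J$. For a link $uwv\in M_2$, include $wv$ if the link belongs to $J$, and include $wu$ otherwise.

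**Step 2.** For every $z\in R$ that is not the centre of a link in $M_1$, include $zc_1(z)$.

**Step 3.** Treat the non-centres $z\in R$ with parents before children. Include $zc_2(z)$ if and only if $z$ has no incoming edge. Here an *incoming edge* of a vertex $z$ is either an edge at $z$ from Step 1, or an edge $wz$ included in Step 2 or 3 because $z\in\{c_1(w),c_2(w)\}$.

Edges from Step 1 have both ends in $U$. Each edge from Steps 2 and 3 joins a parent to a child outside $U$. So no edge is included twice.

**Lemma 8.** *In $L_J$, every vertex of $R$ has degree two and every vertex of $H$ has degree at most one. Every component with an edge is a path whose ends lie in $H$ and whose interior lies in $R$.*

*Proof.* A centre belongs to $U$, so it receives no edge from its parent in Step 2 or 3. The centre of a link in $M_1$ has its two edges from Step 1. The centre of a link in $M_2$ has one edge from Step 1 and one from Step 2. Thus all centres have degree two.

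A non-centre $z$ has at most one incoming edge. Indeed, if $z\in U$, then its incoming edges all come from Step 1, and there is at most one because the links and $xy$ are vertex-disjoint. If $z\notin U$, then an incoming edge can only come from its unique parent.

Vertices of $H$ have only incoming edges, so they have degree at most one. A non-centre $z\in R$ has the edge $zc_1(z)$, together with exactly one of an incoming edge and $zc_2(z)$. So it has degree two.

For every non-centre $z$, Step 2 puts the whole path $F_1(z)$ in $L_J$, because this path contains no centre. Every centre is adjacent in $L_J$ to an end of its link, and that end is a non-centre. Hence every component of $L_J$ meets $H$. No component is therefore a cycle, and the last assertion follows from the degrees. ∎

Define a multigraph $\Gamma_J$ on the vertex set $\mathcal Q$, with loops allowed. It has one edge for each nontrivial path component of $L_J$, joining the cliques that contain the two ends of the path. The degree of $Q$ in $\Gamma_J$ is $\sum_{z\in Q}\deg_{L_J}(z)$.

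**Lemma 9.** *Every $\Gamma_J$ is connected. For some $J\subseteq M_2$, all degrees of $\Gamma_J$ are even.*

*Proof.* Let $g\in M_1$ have ends $u,v$. The connected graph $F_1(u)\cup g\cup F_1(v)$ lies in $L_J$, and it meets the distinct cliques $q_1(u)$ and $q_1(v)$. By Lemma 8, these cliques are adjacent in $\Gamma_J$. Thus $\Gamma_J$ contains $T_1$, and it is connected by (5).

Now let $g\in M_2$ have ends $u,v$, and consider the effect of changing whether $g$ belongs to $J$. The paths $F_2(u)$ and $F_2(v)$ are disjoint. Otherwise, since parents are unique, one of them would contain the first vertex of the other. This is impossible because $u$ and $v$ are distinct vertices of $U$.

In Step 1, the change toggles the presence of an incoming edge at $u$ and at $v$, and at no other non-centre. Step 2 is unaffected. In Step 3, toggling the incoming edge at a non-centre $z\in R$ toggles the edge $zc_2(z)$. This is the only possible incoming edge of the non-centre $c_2(z)$. So the change propagates along $F_2(u)$ and $F_2(v)$, and nowhere else.

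It follows that the only vertices of $H$ whose degrees change are the last vertices of these two paths, and each of the two degrees changes by one. In $\Gamma_J$, the parity of the degree therefore changes exactly at $q_2(u)$ and $q_2(v)$. These are the ends of the edge of $T_2$ corresponding to $g$.

Let $O$ be the set of vertices of odd degree in $\Gamma_\emptyset$. It has even size. Pair up its elements, and take the symmetric difference of the paths in $T_2$ that join the pairs. This is a set of edges of $T_2$ whose odd-degree vertices are exactly those of $O$. For the corresponding set $J\subseteq M_2$, all degrees of $\Gamma_J$ are even. ∎

### 3.6. Splicing at the cliques

Take $J$ as in Lemma 9. The multigraph $\Gamma_J$ has at least one edge, namely the one given by the path containing $xy$. So it has an Euler tour, and this tour visits every $Q\in\mathcal Q$.

The tour orients the nontrivial paths of $L_J$ and orders them cyclically. The last vertex of each path and the first vertex of the next are distinct vertices of one clique of $\mathcal Q$. Join each such pair by the edge between them.

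This gives a single cycle in $G^+$. It contains all of $R$, the edge $xy$, and at least one joining edge inside each $Q\in\mathcal Q$. For each $Q$, replace one joining edge inside $Q$ by a path through all vertices of $Q$ that are not yet on the cycle.

The result is a Hamilton cycle of $G^+$ through $xy$. Deleting $xy$ leaves a Hamilton path of $G$ from $x$ to $y$. This proves Theorem 1. ∎

## 4. Proofs of Theorems 2 and 4

In both proofs we may assume that $G$ is not complete. Let $\mathcal Q$ be a maximal family of pairwise disjoint cliques of size 200, and let $R$ be the set of remaining vertices. Then $\omega(G[R])\le199$. We verify the hypotheses of Theorem 1.

**Proof of Theorem 2.** Put $\tau=\max\{200,7\rho(G)\}$. Every nonempty independent set $I$ satisfies $|N(I)|\ge\tau|I|$. For $|I|=1$, this follows from $\delta(G)\ge2\tau$. For $|I|\ge2$, it holds because $G-N(I)$ has at least $|I|$ components.

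Every nonempty $X\subseteq R$ contains an independent set $I$ with $|I|\ge|X|/\rho(G)$. Hence
$$|N(X)|\ge|N(I)|-|X|\ge\frac{\tau|X|}{\rho(G)}-|X|\ge6|X|,$$
and Theorem 1 applies.

For the second assertion, note that $|X|/\alpha(G[X])\le\chi(G[X])$ for every nonempty $X$. So $\rho(G)\le f(199)$ for every $G$ in the class. ∎

**Proof of Theorem 4.** In the line graph of a hypergraph of rank at most $r$, every neighbourhood is covered by at most $r$ cliques. So in both parts, $G$ is $K_{1,r+1}$-free and $200r$-connected.

Suppose that $G-S$ is disconnected. Each of its components has at least $200r$ neighbours in $S$, and each vertex of $S$ has neighbours in at most $r$ components. Thus $r|S|\ge200r\cdot c(G-S)$, and $G$ is 200-tough.

Put $\Delta=\binom{r+199}{r}$ in part (a), and $\Delta=199r$ in part (b). In both parts, $\delta(G)\ge7\Delta$.

Every vertex of $G$ has at most $\Delta$ neighbours in $R$. In (a), these neighbours contain neither an independent set of size $r+1$ nor a clique of size 200, so the Erdős–Szekeres bound on Ramsey numbers applies. In (b), they are covered by at most $r$ cliques of $G[R]$, each of size at most 199.

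Every $X\subseteq R$ therefore sends at least $6\Delta|X|$ edges to $V(G)\setminus R$. Each vertex of $V(G)\setminus R$ receives at most $\Delta$ of these edges. Hence $|N(X)|\ge6|X|$, and Theorem 1 applies. ∎
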